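\documentclass[letterpaper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setup}[theorem]{Set-up}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{theorem}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sK}{\mathscr K}
\newcommand{\sL}{\mathscr L}
\newcommand{\sO}{\mathscr O}
\newcommand{\sV}{\mathscr V}
\newcommand{\sW}{\mathscr W}
\newcommand{\sX}{\mathscr X}
\newcommand{\bC}{\mathbb C}
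\newcommand{\bD}{\mathbb D}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title{The Poincar\'e problem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We attach a Hodge theoretic birational invariant to the leaves of an
  algebraically integrable foliation, extending the genus of a curve. We show that
  it controls the denominators of the determinant of a pluricanonical direct image
  on the space of leaves. As a consequence we solve the Poincar\'e problem, in every
  dimension and rank, for foliations whose leaves have good minimal models and
  maximal variation: the degree of the general leaf is explicitly bounded by this
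  invariant and the degree of the foliation. For abelian or K3 leaves the bound
  involves only the dimension and the degree of the foliation. For curves of genus
  $g$ we find first integrals whose degree is at most quadratic in $g$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Whether an algebraic differential equation has a rational first integral of a given
degree is a question of elimination theory. The difficulty is to know which degrees
have to be tried. For this reason Poincar\'e \cite{Poi91} asked for a bound on the
degree of the general leaf of an algebraically integrable foliation of the plane.
Painlev\'e \cite{Pai97} raised the related question of recognizing the foliations
whose leaves have a prescribed genus.

The degree of the foliation alone gives no bound, and Lins Neto \cite{LN02} showed
that it does not help to fix the analytic types of the singularities. A positive
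answer came from birational geometry. Following Pereira \cite{Per02}, Pereira and
Svaldi \cite{PS19} proved that if a foliation $\sF$ of $\bP^2$ is birational to a
non-isotrivial fibration of genus $g\geq2$, then the closure $L$ of its general
leaf satisfies
\begin{equation}\label{eq:star}
  \deg L\leq c(g)\cdot\deg\sF, \tag{$\star$}
\end{equation}
with an explicit constant $c(g)$. Spicer and Svaldi \cite{SS23} later showed that
$c(g)$ can be taken to be linear in $g$. No assumption is made on the singularities
of $\sF$ or of $L$.

The purpose of this paper is to prove an inequality of this form for foliations of
arbitrary rank in arbitrary dimension. We first need a substitute for the genus.
The canonical volume would serve for leaves of general type, but it vanishes for
all others. We use the following invariant instead.

\begin{definition}\label{def:beta}
  Let $\Phi$ be a projective manifold of dimension $r$ and let
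  $0\neq s\in H^0(\Phi,\omega_\Phi^m)$, where $m\geq2$. Let $Z_s$ be a resolution,
  possibly disconnected, of the cyclic cover $\{\eta\in\omega_\Phi\mid\eta^m=s\}$.
  Let $T(Z_s)\subseteq H^r(Z_s,\bQ)$ be the smallest rational sub-Hodge structure
  whose complexification contains $H^{r,0}(Z_s)$. We set
  \[
    \beta_m(\Phi):=\max_s\ \dim T(Z_s).
  \]
  This is a birational invariant of $\Phi$.

  Let $\sF$ be an algebraically integrable foliation whose general leaf has
  non-zero $m$-th plurigenus. We let $\beta_m(\sF)$ be the least integer that
  bounds $\beta_m(\Phi)$ for the smooth projective models $\Phi$ of the very general
  leaves. The minimum of these numbers over all such $m\geq2$ is denoted by
  $\beta(\sF)$.
\end{definition}

If the leaves are curves of genus $g\geq2$, then $\beta(\sF)\leq 8g-6$ by the
Riemann--Hurwitz formula.

\begin{theorem}[see Theorem~\ref{thm:precise} for the explicit form]\label{thm:main}
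  Let $\sF$ be an algebraically integrable foliation of codimension $q$ on $\bP^n$.
  Assume that the general leaf has a good minimal model and that the leaves have
  maximal variation. Then there is an explicit constant $c$, depending only on $q$
  and $\beta(\sF)$, such that the field of rational first integrals of $\sF$ is
  generated by quotients of forms of degree at most $c\cdot\deg\sF$. Moreover, the
  closure $L$ of the general leaf satisfies
  \[
    \deg L\leq (c\cdot\deg\sF)^q.
  \]
\end{theorem}

When $q=1$, maximal variation means that the leaves are not birationally isotrivial,
and the conclusion has the same shape as \eqref{eq:star}. Good minimal models exist
for varieties of general type \cite{BCHM} and for non-uniruled varieties of
dimension at most three, and the minimal model program predicts them for every
non-uniruled variety. Neither the assumption on the variation nor the dependence on
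$\beta(\sF)$ can be dropped, see Remark~\ref{rem:examples}.

\begin{corollary}\label{cor:main}
  Let $\sF$ be an algebraically integrable foliation of codimension $q$ on $\bP^n$
  whose leaves have maximal variation. Then $\deg L\leq(c\cdot\deg\sF)^q$, where $c$
  depends only on
  \begin{enumerate}
  \item $n$, if $L$ is birational to an abelian variety or to a K3 surface;
  \item $n$ and $b$, if $L$ is birational to a projective manifold with trivial
    canonical bundle and middle Betti number $b$;
  \item $n$ and $v$, if $L$ is of general type with canonical volume at most $v$.
  \end{enumerate}
\end{corollary}

In the first two cases no polarization of the leaves is fixed, so the leaves are not
confined to a bounded family.

\subsection{Foliations by curves}
The constant in Theorem~\ref{thm:main} grows at least exponentially with
$\beta(\sF)$. For systems of ordinary differential equations a different argument,
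based on the hyperbolicity of the moduli stack of curves, gives polynomial growth.

\begin{theorem}\label{thm:curves}
  For every $n$ there is a constant $c_n$ with the following property. Let $\sF$ be
  a foliation on $\bP^n$ whose leaves are algebraic curves of geometric genus
  $g\geq2$ and have maximal variation. Then the field of rational first integrals of
  $\sF$ is generated by quotients of forms of degree at most $c_n\,g^2\deg\sF$, and
  $\deg L\leq(c_n\,g^2\deg\sF)^{n-1}$.
\end{theorem}

For $n=2$ the linear bound of \cite{SS23} is stronger. We do not know whether $g^2$
can be replaced by $g$ when $n\geq3$.

\subsection{Outline of the proof}
Let $f:X\dashrightarrow B$ be the map to the space of leaves. The pluricanonical
forms on the leaves define a nef and big $\bQ$-divisor $\lambda$ on a suitable
smooth model of $B$. We estimate $\lambda$ from both sides.

\subsubsection{The lower bound}
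The divisor $\lambda$ is integral on an alteration of $B$, whose degree we cannot
control. We show in Section~\ref{sec:denominators} that its coefficients on $B$ are,
modulo integers, sums of growth exponents of pluricanonical forms. Each such
exponent comes from an eigenvalue of the local monodromy on one of the Hodge
structures $T(Z_s)$. So a multiple of $\lambda$ that depends only on $\beta(\sF)$ is
Cartier, and an adjoint linear system of this multiple is birational.

\subsubsection{The upper bound}
Near a regular point of $\sF$ all leaves contain polydiscs of the same size, however
badly they degenerate elsewhere. Hence the jets of a pluricanonical form at such a
point are dominated by its integral over the leaf. In Section~\ref{sec:wronskian} we
deduce that a Wronskian of these forms has no poles. This bounds the degree of
$f^*\lambda$ in terms of the degree of $\sF$. The two estimates are combined in
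Section~\ref{sec:main}.

\subsection{Related results}
There are many bounds for the degree of an invariant subvariety under assumptions on
its singularities or on those of the foliation. See Cerveau--Lins Neto \cite{CLN91}
and Carnicer \cite{Car94} for the plane, and Soares \cite{Soa97}, Brunella--Mendes
\cite{BM00} and Esteves--Kleiman \cite{EK03} for higher dimensions. The closest
higher dimensional result to ours is due to Han, Jiao, Li and Liu \cite{HJLL}. They
bound the volume of an algebraically integrable foliation of general type from below
in terms of the volume of its leaves, and this offers another route to
Corollary~\ref{cor:main}(iii). It does not apply to leaves of smaller Kodaira
dimension. For the birational geometry of foliations we refer to the survey
\cite{CS26}.

Several ideas in the proof have been used before. Fujino and Mori \cite{FM00} bounded
the denominators in the canonical bundle formula by a Betti number of the canonical
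cover of the fiber. Theorem~\ref{thm:denominators} extends their argument to fibers
of positive Kodaira dimension. The rank of a local system coming from a cyclic cover
governs the Arakelov inequalities of Kov\'acs and Taji \cite{KT24}, and $\beta_m$ is
a fiberwise, birational variant of their Viehweg number. The use of a Wronskian to
compare a direct image with the relative canonical bundle goes back to Arakelov
\cite{Ara71}, and the use of adjoint linear systems in the Poincar\'e problem to
\cite{PS19}.

\section{Preliminaries and background}\label{sec:prelim}

We work over $\bC$. An \emph{alteration} is a generically finite surjective morphism
from a projective manifold.

\begin{definition}
  A \emph{foliation} of rank $r$ on a projective manifold $X$ of dimension $n$ is a
  saturated subsheaf $\sF\subset T_X$ of rank $r$ that is closed under the Lie
  bracket. We assume that $0<r<n$ and set $q:=n-r$. We write $\Omega_\sF:=\sF^*$ and
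  $\omega_\sF=\sO_X(K_\sF):=\det\Omega_\sF$. The \emph{regular locus} of $\sF$ is
  the open set where $\sF$ is a subbundle. Its complement has codimension at least
  two. If $X=\bP^n$, then $\deg\sF=\deg K_\sF+r$.

  The foliation is \emph{algebraically integrable} if it is generically the kernel
  of $df$ for a dominant rational map $f:X\dashrightarrow B$ with irreducible
  general fibers. Then $\bC(B)$ is the field of \emph{rational first integrals}. The
  leaves have \emph{maximal variation} if a resolution of $f$ has variation $q$ in
  the sense of Viehweg \cite{Vie83}.
\end{definition}

\begin{notation}
  We fix an ample divisor $H$ on $X$. For a cycle $V$ of dimension $i$ we set
  $\deg_HV:=V\cdot H^i$. For a rational map $\psi:X\dashrightarrow\bP^M$ we let
  $\deg_H\psi$ be the degree of the mobile linear system that defines it. Pull-backs
  of divisors by rational maps from $X$ are taken on the domain of definition.
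\end{notation}

\begin{setup}\label{setup}
  Let $\sF$ be algebraically integrable and let $f:X\dashrightarrow B$ be as above,
  with $B$ a projective manifold. Choose a dense open set $B^\circ\subseteq B$ and a
  smooth projective family $\Phi\to B^\circ$ that is birational to $X$ over $B$. Its
  fibers $\Phi_b$ are smooth models of the leaves. For a given $m\geq1$ let $\sW_m$
  be the direct image of $\omega^m_{\Phi/B^\circ}$. We assume that
  $N:=\rank\sW_m>0$. We will change the birational model $B$ and shrink $B^\circ$ as
  needed. In particular, $\sW_m$ is a vector bundle with fibers
  $H^0(\Phi_b,\omega^m_{\Phi_b})$. For an element $s$ of such a fiber we set
  \[
    I(s):=\int_{\Phi_b}|s|^{2/m}.
  \]
  This is a birational invariant, and $I(as)=|a|^{2/m}I(s)$ for $a\in\bC$.
\end{setup}

\subsection{The invariant $\beta_m$}
We write $\varphi$ for Euler's function.

\begin{lemma}\label{lem:beta}
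  Let $\Phi$ be a projective manifold of dimension $r$ and let $m\geq2$ be such that
  $N:=h^0(\Phi,\omega_\Phi^m)>0$. Then $\varphi(m)\leq\beta_m(\Phi)$ and
  $2N\leq\beta_m(\Phi)$.
\end{lemma}

\begin{proof}
  Choose $\pi:Z_s\to\Phi$ equivariantly for the group $\mu_m$ of $m$-th roots of
  unity. It carries a tautological holomorphic $r$-form $\eta_s$ with
  $\eta_s^m=\pi^*s$. The group $\mu_m$ acts on the rational vector space $T(Z_s)$,
  and it acts on $\eta_s$ by a primitive character. This gives the first inequality.

  For the second we may assume that the mobile part of $|mK_\Phi|$ is free. Let $s$
  be general, so that the mobile part of its divisor is smooth, with local equation
  $x$. For $s'\in H^0(\Phi,\omega^m_\Phi)$ the density $|s'|^2/|s|^{2(m-1)/m}$ is
  locally $O(|x|^{-2(m-1)/m})$, hence integrable. Therefore the meromorphic $r$-form
  $\pi^*s'/\eta_s^{m-1}$ is holomorphic, and $h^{r,0}(Z_s)\geq N$.
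\end{proof}

\begin{lemma}\label{lem:T}
  Let $h:Z\to C$ be a smooth projective morphism of relative dimension $r$ onto a
  smooth connected curve. Then there is a sub-variation of Hodge structure
  $\bT\subseteq R^rh_*\bQ$ such that $\bT_t=T(Z_t)$ for all but countably many
  $t\in C$.
\end{lemma}

\begin{proof}
  Trivialize the local system on the universal cover of $C$. For a rational subspace
  $S$, consider the set of points at which $S$ is a sub-Hodge structure whose
  complexification contains $H^{r,0}$. This set is analytic, so it is either
  discrete or everything. The subspaces for which it is everything are closed under
  intersection, and the smallest one is invariant under monodromy. It defines $\bT$,
  since there are only countably many $S$.
\end{proof}

\subsection{Semipositivity and effective birationality}

\begin{lemma}\label{lem:nef}
  In Set-up~\ref{setup}, let $\Gamma\subset X$ be a general complete intersection
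  curve of sufficiently large multiples of $H$. Then $\Gamma$ lies in the regular
  locus of $\sF$, and $\Omega_\sF|_\Gamma$ is nef. In particular,
  $0\leq\mu_{\max}(\Omega_\sF|_\Gamma)\leq K_\sF\cdot\Gamma$.
\end{lemma}

\begin{proof}
  Otherwise, by the Mehta--Ramanathan theorem, the maximal destabilizing subsheaf of
  $\sF$ has positive slope. Such a subsheaf is a foliation with algebraic and
  rationally connected leaves \cite{BM16}, \cite[Thm.~1.1]{CP19}. Then the leaves of
  $\sF$ are uniruled, which contradicts $N>0$.
\end{proof}

\begin{lemma}[cf.~\cite{EKL95}]\label{lem:EKL}
  Let $\Lambda$ be a nef and big Cartier divisor on a projective manifold $B$ of
  dimension $q$. Then $|K_B+(2q^2+1)\Lambda|$ defines a birational map.
\end{lemma}

\begin{proof}
  By \cite[Thm.~1]{EKL95} the Seshadri constant of $\Lambda$ at a very general point
  is at least $1/q$. Let $\pi$ be the blow-up of two such points, with exceptional
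  divisors $E_1$ and $E_2$. Then $\pi^*\Lambda+\sum_i(q^2\pi^*\Lambda-qE_i)$ is nef
  and big. By Kawamata--Viehweg vanishing, the linear system separates the two
  points.
\end{proof}

\begin{fact}[{\cite[Thm.~1.3]{HMX14}}]\label{fact:HMX}
  For every $q$ there is an integer $k_q>0$ with the following property. Let
  $(B,\Delta)$ be a projective log canonical pair of dimension $q$ such that
  $K_B+\Delta$ is big and the coefficients of $\Delta$ are of the form $1-1/\nu$
  with $\nu\in\bN\cup\{\infty\}$. Then $|\lfloor k_q(K_B+\Delta)\rfloor|$ defines a
  birational map.
\end{fact}

\section{Pluricanonical direct images and their denominators}\label{sec:denominators}

Throughout this section we work in Set-up~\ref{setup}. We assume that $m\geq2$, that
the general leaf has a good minimal model, and that the leaves have maximal
variation.

\subsection{The extension of $\sW_m$ over an alteration}
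The next proposition assembles known results in the form that we need. We write $dA$
for the Lebesgue measure in a local coordinate.

\begin{proposition}\label{prop:E}
  After shrinking $B^\circ$, there are an alteration $\tau:B'\to B$ and a vector
  bundle $\sE$ on $B'$ that extends $\tau^*\sW_m$ and has the following properties.
  \begin{enumerate}
  \item\label{E:norm} Let $\gamma:C\to B'$ be a morphism from a smooth curve such
    that $\tau\gamma(C)$ meets $B^\circ$, and let $t$ be a local coordinate at a
    point $0\in C$. A germ $s$ of a meromorphic section of $\gamma^*\sE$ at $0$ is
    holomorphic if and only if
    \begin{equation}\label{eq:norm}
      \int_{|t|\ll1}|t|^{\varepsilon-2}\,I(s(t))\,dA<\infty
      \quad\text{for every }\varepsilon>0.
    \end{equation}
  \item\label{E:nef} $\sE$ is nef.
  \item\label{E:big} If $j\geq1$ and $\bigwedge^j\sE\to\sL$ is a non-zero morphism
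    to a line bundle, then $\sL$ is big. In particular, $\det\sE$ is big.
  \end{enumerate}
  The same holds for the pull-back of $\sE$ to any alteration of $B'$.
\end{proposition}

\begin{proof}
  By \cite{AK00} the family has a weakly semistable model over some alteration $B'$.
  This model has canonical singularities and is locally stable over $B'$. By
  \cite[Thms.~1.1, 2.12]{HX13} it has a good minimal model $p:\sX\to B'$ over $B'$.
  Over a smooth base, local stability amounts to the log canonicity of the pairs
  $(\sX,p^*D)$ with $D$ snc. So $p$ is again locally stable, see
  \cite[4.54--4.59]{Kol23}. The sheaf $\omega^{[m]}_{\sX/B'}$ is then flat over $B'$
  and commutes with base change \cite[4.33]{Kol23}. Set
  $\sE:=p_*\omega^{[m]}_{\sX/B'}$. We shrink $B^\circ$ so that the fibers of $p$
  above it have canonical singularities and are birational to the corresponding
  $\Phi_b$.

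  Let $\gamma$ be as in \ref{E:norm} and let $p_C:\sX_C\to C$ be the base change.
  Every fiber $\sX_t$ is reduced and $(\sX_C,\sX_t)$ is log canonical. Hence $\sX_C$
  has canonical singularities. Since $(m-1)K_{\sX_C}$ is relatively semiample,
  $R^1p_{C*}\omega^{[m]}_{\sX_C/C}$ is torsion free by Koll\'ar's theorem
  \cite[10.15]{Kol95}, applied on a log resolution. So
  $h^0(\sX_t,\omega^{[m]}_{\sX_t})$ is constant along $C$. Every point of $B'$ lies
  on such a curve. By Grauert's theorem $\sE$ is locally free and commutes with base
  change.

  We may thus regard $s\cdot(dt)^m$ as a meromorphic $m$-canonical form on $\sX_C$.
  Up to a constant, the integral in \eqref{eq:norm} equals
  $\int|t|^{\varepsilon-2}|s\cdot(dt)^m|^{2/m}$, taken over a neighborhood of
  $\sX_0$. If $s$ is holomorphic, then it is finite, because
  $(\sX_C,(1-\varepsilon/2)\sX_0)$ is klt. If not, then the form has a pole along a
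  component of the reduced divisor $\sX_0$, and the integral diverges for
  $\varepsilon<2/m$. This proves \ref{E:norm}.

  The base change of $p$ to an alteration of $B'$ has the same properties as $p$. In
  particular, its total space has canonical singularities. So the pull-back of $\sE$
  is the direct image of the $m$-th power of the relative canonical bundle of any
  resolution. By Fujino's theorem \cite[Thm.~1.6]{Fuj16} this sheaf is nef for a
  suitable alteration. This proves \ref{E:nef}. It also shows that the last
  assertion follows from the others.

  Item \ref{E:big} is essentially due to Kawamata and Viehweg. We recall why it
  holds for every $m\geq2$. Let $Y\to\sX$ be a resolution, with induced morphism
  $p':Y\to B'$. As the variation is maximal, $\det p'_*\omega^a_{Y/B'}$ is big for
  some $a$ \cite[Thm.~1.1]{Kaw85}. By \cite[Thm.~3.5]{Vie83} it follows that
  $K_{Y/B'}\sim_\bQ G+p'^*A$, with $G$ effective and $A$ an ample $\bQ$-divisor. Let
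  $\theta$ be a K\"ahler form in the class of $A$. Then $\omega_{Y/B'}$ has a
  singular metric $h_1$ with curvature $[G]+p'^*\theta$. Let $h_2$ be the relative
  $m$-Bergman metric on $\omega_{Y/B'}$. It is semipositively curved \cite{BP08}, and
  on a general fiber it is comparable to $(\sum|s_i|^2)^{-1/m}$, where the $s_i$
  form a basis of the $m$-canonical forms.

  For $0<\varepsilon\ll1$ the metric $h=h_1^\varepsilon h_2^{m-1-\varepsilon}$ on
  $\omega^{m-1}_{Y/B'}$ has curvature at least $\varepsilon p'^*\theta$, and every
  $m$-canonical form on a general fiber is square integrable with respect to $h$.
  Hence $p'_*(\omega^m_{Y/B'}\otimes\mathscr I(h))\subseteq\sE$ is generically an
  equality. By \cite{PT18} the $L^2$-metric on this subsheaf has curvature at least
  $\varepsilon\theta$. It induces a singular metric on $\sL$ with curvature at least
  $j\varepsilon\theta$. So $\sL$ is big.
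\end{proof}

\subsection{Descent to the space of leaves}
Fix a non-zero rational section $\varpi$ of $\det\sW_m$ on $B^\circ$. It defines a
rational section of $\det\sE$, whose divisor we denote by $\lambda'$.

\begin{lemma}\label{lem:descent}
  After a birational modification of $B$ and a further alteration of $B'$, there is
  a nef and big $\bQ$-divisor $\lambda$ on $B$ with $\tau^*\lambda=\lambda'$.
\end{lemma}

\begin{proof}
  We may assume that $\bC(B')/\bC(B)$ is Galois and that its group $G$ acts on $B'$.
  The condition \eqref{eq:norm} refers only to the family over $B^\circ$. Applying
  it to curves that are transversal to the prime divisors of $B'$, we see that the
  natural action of $G$ on $\tau^*\sW_m$ extends to $\sE$. Since $\varpi$ is
  invariant, so is $\lambda'$. Thus $\lambda'$ is the pull-back of a $\bQ$-divisor
  on the $\bQ$-factorial variety $B'/G$. Replace $B$ by a resolution of $B'/G$, let
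  $\lambda$ be the pull-back of this divisor, and replace $B'$ by a modification
  that maps to $B$. By Proposition~\ref{prop:E}, $\lambda$ is nef and big.
\end{proof}

\subsection{Bounding the denominators}

\begin{notation}
  For $\beta\in\bN$ we set $\ell(\beta):=\lcm\{k\in\bN\mid\varphi(k)\leq\beta\}$.
\end{notation}

\begin{theorem}\label{thm:denominators}
  The divisor $\ell(\beta_m(\sF))\cdot\lambda$ is integral.
\end{theorem}

\begin{proof}
  Write $\beta=\beta_m(\sF)$ and $\ell=\ell(\beta)$. Let $P$ be a component of
  $\lambda$, with coefficient $x$. Choose a smooth curve $C\subseteq B$ that passes
  through a very general point and meets $P$ transversally at a point $0$ that lies
  on no other component of $\lambda$. Then $\beta_m(\Phi_b)\leq\beta$ for all but
  countably many $b\in C\cap B^\circ$. Let $t\in\bC(C)$ be a uniformizer at $0$.

  Choose a finite cover $C'\to C$ that lifts to a morphism $\gamma:C'\to B'$, and a
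  point of $C'$ over $0$. We may assume that its ramification index $e$ is divisible
  by $\ell$. Let $u$ be a local coordinate at this point with $u^e=t$. Then $\varpi$
  has order $ex$ as a section of $\gamma^*\det\sE$.

  Let $V$ be the space of germs of meromorphic sections of $\sW_m|_C$ at $0$, a
  vector space over the field $\bC(\{t\})$ of convergent Laurent series. The
  holomorphic germs of $\gamma^*\sE$ form a $\bC\{u\}$-lattice $M$ in
  $V\otimes\bC(\{u\})$. The group $\mu_e$ acts on the latter space by rotating $u$,
  and $V$ is the space of invariants. By \eqref{eq:norm} the lattice $M$ is
  preserved. Lifting an eigenbasis of $M/uM$ to eigenvectors, we find a basis of $M$
  of the form
  \[
    u^{-a_1}w_1,\ \dots,\ u^{-a_N}w_N,\qquad a_i\in\bZ,\quad w_i\in V.
  \]
  After truncating Laurent series we may assume that the $w_i$ are rational sections
  on $C$. The quotient of $\varpi$ by $w_1\wedge\dots\wedge w_N$ is a meromorphic
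  function of $t$. Hence
  \begin{equation}\label{eq:coefficient}
    x\equiv\frac{a_1+\dots+a_N}{e}\pmod{\bZ}.
  \end{equation}

  Fix $i$ and write $w=w_i$ and $a=a_i$. Over a dense open subset of $C$, suitable
  models of the covers $Z_{w(t)}$ form a smooth projective family. The tautological
  forms $\eta_{w(t)}$ give an algebraic section $\eta$ of its Hodge bundle $F^r$.
  The square of the Hodge norm of $\eta$ is a constant multiple of $I(w(t))$. By
  Lemma~\ref{lem:T}, $\eta$ lies in a rational sub-variation $\bT$ of rank at most
  $\beta$. The local monodromy of $\bT$ at $0$ is quasi-unipotent. It is defined
  over $\bQ$, so the order $k$ of each of its eigenvalues satisfies
  $\varphi(k)\leq\beta$. Therefore the monodromy becomes unipotent after the base
  change $t=z^\ell$.

  By the regularity of the Gauss--Manin connection we can write $\eta=z^j\eta_0$,
  where $j\in\bZ$ and $\eta_0$ is a section of Deligne's canonical extension that
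  does not vanish at $z=0$. By Schmid's estimates \cite{Sch73}, the Hodge norm of
  $\eta_0$ lies between two powers of $-\log|z|$. Consequently, for $b\in\bZ$,
  \[
    I(u^{-b}w)=|u|^{2je/\ell-2b/m+o(1)}\qquad(u\to0).
  \]
  By \eqref{eq:norm}, $u^{-b}w\in M$ if and only if $b\leq mje/\ell$. The right hand
  side is an integer, and the largest $b$ with $u^{-b}w\in M$ is $a$. So
  $a/e=mj/\ell$. Now \eqref{eq:coefficient} shows that $\ell x\in\bZ$.
\end{proof}

\section{Wronskians along the leaves}\label{sec:wronskian}

We return to Set-up~\ref{setup}, with an arbitrary $m\geq1$.

\subsection{The jet map}
On the regular locus of $\sF$ let $J^i$ be the vector bundle of $i$-jets, along the
leaves, of sections of $\omega^m_\sF$. With $J^{-1}=0$, there are exact sequences
\begin{equation*}
  0\longrightarrow\Sym^i\Omega_\sF\otimes\omega_\sF^m\longrightarrow J^i
  \longrightarrow J^{i-1}\longrightarrow0.
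\end{equation*}
Let $U\subseteq X$ be a dense open set that is identified with an open subset of
$\Phi$. Taking the jet of a form on $\Phi_{f(x)}$ at the point $x$ defines morphisms
of vector bundles $j^i:f^*\sW_m\to J^i$ on $U$. Let $\sK_i:=\ker j^i$ and
$N_i:=\rank(\sK_{i-1}/\sK_i)$. We shrink $U$ so that $j^0,\dots,j^{N-1}$ have
constant rank.

\begin{lemma}\label{lem:orders}
  The morphism $j^{N-1}$ is injective, and $\sum_i iN_i\leq\binom N2$.
\end{lemma}

\begin{proof}
  The bundle $f^*\sW_m$ is trivial along each leaf, and differentiation along $\sF$
  maps $\sK_i$ into $\sK_{i-1}$. Suppose that $N_i=0$ for some $i\geq0$. Then
  $\sK_i$ is stable under differentiation. So along a general leaf it is spanned by
  constant sections. These are forms that vanish at every point of an open subset of
  the leaf, hence $\sK_i=0$. Thus the non-zero terms of the sequence $N_0,N_1,\dots$
  form an initial segment, and their sum is $N$. Both claims follow.
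\end{proof}

\begin{notation}\label{not:Gamma}
  Let $\Gamma$ be as in Lemma~\ref{lem:nef}. It meets $U$, and $f$ is defined along
  it. Let $\rho:\Gamma'\to\Gamma$ be a finite morphism from a smooth projective
  curve. Let $\sV$ be a vector bundle on $\Gamma'$ that agrees with $\rho^*f^*\sW_m$
  on a dense open set. Then $j^{N-1}$ induces a rational map
  $j:\sV\dashrightarrow\rho^*J^{N-1}$, which is generically injective.
\end{notation}

\begin{lemma}\label{lem:estimate}
  Let $t$ be a local coordinate at a point $0\in\Gamma'$, and fix a hermitian metric
  on $\rho^*J^{N-1}$. There is a constant $R$ such that
  \[
    |j(s)|^{2/m}\leq R\cdot I(s)
  \]
  for every small $t\neq0$ and every $s$ in the fiber of $\sV$ over $t$.
\end{lemma}

\begin{proof}
  Choose a chart $\bD^r\times\bD^q$ centered at $\rho(0)$, in which the plaques of
  $\sF$ are the polydiscs $\bD^r\times\{y\}$. For small $t\neq0$ the point $\rho(t)$
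  lies in $U$ and close to the center. Let $\Pi$ be the plaque through it and let
  $b=f(\rho(t))$. The complement of $\Pi\cap U$ in $\Pi$ is a proper analytic
  subset, and $\Pi\cap U$ is identified with an open subset of $\Phi_b$. The
  resulting map $\Pi\dashrightarrow\Phi_b$ is meromorphic, hence defined in
  codimension one. So $s$ pulls back to $\sigma\cdot(dz_1\wedge\dots\wedge dz_r)^m$,
  with $\sigma$ holomorphic on $\Pi$, and
  \[
    \int_\Pi|\sigma|^{2/m}\leq I(s).
  \]
  As $|\sigma|^{2/m}$ is plurisubharmonic, its supremum on a smaller polydisc is at
  most a constant times $I(s)$. Cauchy's estimates give the same bound for the
  derivatives of $\sigma$ of order less than $N$. The constants do not depend on
  $t$.
\end{proof}

\begin{lemma}\label{lem:degree}
  If $j$ has no poles, then
  $\deg\sV\leq\bigl(mN+\binom N2\bigr)\deg\rho^*\omega_\sF$.
\end{lemma}

\begin{proof}
  The filtration of $J^{N-1}$ induces a filtration of $\sV$. Its $i$-th graded piece
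  is a subsheaf of rank $N_i$ of $\rho^*(\Sym^i\Omega_\sF\otimes\omega^m_\sF)$. By
  Lemma~\ref{lem:nef}, its degree is at most $N_i(i+m)\deg\rho^*\omega_\sF$. Now sum
  over $i$ and use Lemma~\ref{lem:orders}.
\end{proof}

\subsection{An upper bound for $\lambda$}

\begin{theorem}\label{thm:upper}
  Under the assumptions of Section~\ref{sec:denominators}, the divisor $\lambda$ of
  Lemma~\ref{lem:descent} satisfies
  \[
    \deg_Hf^*\lambda\leq\left(mN+\binom N2\right)\deg_HK_\sF.
  \]
\end{theorem}

\begin{proof}
  Choose $\rho$ so that $f\circ\rho$ lifts to a morphism $\gamma:\Gamma'\to B'$, and
  let $\sV=\gamma^*\sE$. Then $\deg\sV=(\deg\rho)\,f^*\lambda\cdot\Gamma$. Let $s$ be
  a holomorphic section of $\sV$ near a point $0\in\Gamma'$. By
  Lemma~\ref{lem:estimate} and \eqref{eq:norm},
  \[
    \int_{|t|\ll1}|t|^{\varepsilon-2}\,|j(s)|^{2/m}\,dA<\infty
    \quad\text{for every }\varepsilon>0.
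  \]
  So the meromorphic section $j(s)$ has no pole, and Lemma~\ref{lem:degree} applies.
  The statement follows, because $\Gamma$ is numerically a multiple of $H^{n-1}$.
\end{proof}

\section{Degree bounds for first integrals and leaves}\label{sec:main}

A rational map $\psi:X\dashrightarrow\bP^M$ will be called a \emph{complete system
of first integrals} if it is the composition of $f$ with a map that is birational
onto its image. The quotients of its coordinates then generate $\bC(B)$.

\begin{lemma}\label{lem:leaf}
  If $\psi$ is a complete system of first integrals and $L$ is the closure of a
  general leaf, then $\deg_HL\leq(\deg_H\psi)^q/(H^n)^{q-1}$.
\end{lemma}

\begin{proof}
  Resolve the indeterminacy of $\psi$ and let $D$ be the pull-back of a hyperplane.
  Both $D$ and the pull-back of $H$ are nef, and $D^q$ is numerically a positive
  integral multiple of a general fiber. By the Khovanskii--Teissier inequalities
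  \cite[\S1.6]{Laz04},
  \[
    \deg_HL\leq D^q\cdot H^r\leq\frac{(D\cdot H^{n-1})^q}{(H^n)^{q-1}}.\qedhere
  \]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{theorem}[explicit form of Theorem~\ref{thm:main}]\label{thm:precise}
  Let $X$ be a projective manifold of dimension $n$ with an ample divisor $H$, and
  let $\sF$ be an algebraically integrable foliation of codimension $q$ on $X$.
  Assume that the general leaf has a good minimal model and that the leaves have
  maximal variation. Let $m\geq2$ be such that the $m$-th plurigenus $N$ of the
  general leaf is non-zero, and set
  \begin{equation}\label{eq:c}
    c:=(2q^2+1)\cdot\ell(\beta_m(\sF))\cdot\left(mN+\binom N2\right).
  \end{equation}
  Then there is a complete system of first integrals $\psi$ with
  \[
    \deg_H\psi\leq\deg_H\bigl(K_X+(c-1)K_\sF\bigr),
  \]
  and the closure $L$ of the general leaf satisfies
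  \[
    \deg_HL\leq\frac{\bigl(\deg_H(K_X+(c-1)K_\sF)\bigr)^q}{(H^n)^{q-1}}.
  \]
\end{theorem}

\begin{proof}
  Let $B$ and $\lambda$ be as in Lemma~\ref{lem:descent}. By
  Theorem~\ref{thm:denominators}, the divisor
  $\Lambda:=\ell(\beta_m(\sF))\lambda$ is nef, big and Cartier. By
  Lemma~\ref{lem:EKL}, the linear system $|K_B+(2q^2+1)\Lambda|$ yields a complete
  system of first integrals $\psi$, and
  \[
    \deg_H\psi\leq\deg_Hf^*K_B+(2q^2+1)\deg_Hf^*\Lambda.
  \]
  The second term is at most $c\deg_HK_\sF$ by Theorem~\ref{thm:upper}.

  For the first term, note that the saturation of $f^*\omega_B$ in $\Omega^q_X$ is
  the determinant of the conormal sheaf of $\sF$. So there is an injection
  \begin{equation}\label{eq:conormal}
    f^*\omega_B\hookrightarrow\sO_X(K_X-K_\sF).
  \end{equation}
  Hence $\deg_Hf^*K_B\leq\deg_H(K_X-K_\sF)$. This proves the bound for $\psi$, and
  the bound for $L$ follows from Lemma~\ref{lem:leaf}.
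\end{proof}

To deduce Theorem~\ref{thm:main}, choose $m$ with $\beta_m(\sF)=\beta(\sF)$. By
Lemma~\ref{lem:beta} we have $\varphi(m)\leq\beta(\sF)$ and $2N\leq\beta(\sF)$. So
the constant \eqref{eq:c} is explicitly bounded in terms of $q$ and $\beta(\sF)$. On
$\bP^n$ we have $\deg K_X<0$, and $0\leq\deg K_\sF\leq\deg\sF$ by
Lemma~\ref{lem:nef}. Therefore $\deg\psi\leq c\cdot\deg\sF$.\qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
  In each case the leaves have good minimal models, so it suffices to bound
  $\beta(\sF)$. If $\omega_\Phi$ is trivial and $m=2$, then $Z_s$ consists of two
  copies of $\Phi$. Hence $\beta_2(\Phi)\leq2b_r(\Phi)$, which gives (i) and (ii).

  For (iii) we use \cite{HM06}, \cite{Tak06}. There is an $m=m(r)\geq2$ for which
  $|mK_\Phi|$ is birational on every $r$-fold of general type, and those of volume
  at most $v$ are birational to the fibers of finitely many smooth projective
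  families. After stratifying the bases, the pairs $(\Phi,s)$ are parametrized by a
  scheme of finite type. After a further stratification the covers $Z_s$ have
  simultaneous resolutions. So their Betti numbers, and with them $\beta_m(\Phi)$,
  are bounded in terms of $r$ and $v$.
\end{proof}

\begin{remark}\label{rem:examples}
  Let $g\geq2$ and let $p(x)$ be a square-free polynomial of degree $2g+1$. For
  every $a\geq1$ the curves $y^2=t\,x^{2a}p(x)$ are the leaves of the plane foliation
  \[
    2xp\,dy-y(2ap+xp')\,dx=0,
  \]
  whose degree is at most $2g+2$. They have genus $g$ and degree $2a+2g+1$. So the
  assumption on the variation is needed.

  The curves $x^{2g}(y^2-x+1)=t$ have degree $2g+2$, and they are the leaves of a
  foliation of degree at most two. They are birational to $w^2=x^{2g+1}-x^{2g}+t$.
  These curves have genus $g$, and they vary in moduli because one member of the
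  family is irreducible with a single node. So the dependence on $\beta(\sF)$ is
  needed too.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:curves}}
Here $X=\bP^n$, $r=1$ and $q=n-1$. The restriction of a divisorial valuation of
$\bC(X)$ to $\bC(B)$ is trivial or divisorial. After blowing up $B$ we may therefore
assume that $f$ maps no divisor of $X$ into a subset of codimension at least two, and
that $B\setminus B^\circ$ is an snc divisor.

For a component $P$ of $B\setminus B^\circ$ let $\nu_P\in\bN\cup\{\infty\}$ be the
order, in the mapping class group, of the monodromy of $\Phi\to B^\circ$ around $P$.
For a prime divisor $E\subset X$ that maps onto $P$, let $e_E$ be its multiplicity in
$f^*P$. We call $E$ \emph{bad} if $\nu_P=\infty$ or if $\nu_P$ does not divide $e_E$.
Set
\[
  \Delta:=\sum_P\left(1-\frac1{\nu_P}\right)P
  \qquad\text{and}\qquad
  D:=\sum_{E\text{ bad}}E.
\]

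\begin{lemma}\label{lem:bad}
  We have $\deg D\leq6g(g+1)\deg K_\sF$.
\end{lemma}

\begin{proof}
  Let $\Gamma$ be as in Notation~\ref{not:Gamma}, and let $h:S\to\Gamma$ be the
  relatively minimal model of the pull-back of $\Phi$. The monodromy of $h$ around
  each point of $D\cap\Gamma$ is non-trivial. So $h$ has at least $D\cdot\Gamma$
  singular fibers. By Noether's formula,
  \[
    12\deg h_*\omega_{S/\Gamma}
    =K_{S/\Gamma}^2+\sum_{t\in\Gamma}\bigl(\chi_{\rm top}(S_t)+2g-2\bigr).
  \]
  Here $K^2_{S/\Gamma}\geq0$ by \cite{Ara71}. Since $g\geq2$, every singular fiber
  contributes at least $1$ to the sum. Hence
  $D\cdot\Gamma\leq12\deg h_*\omega_{S/\Gamma}$.

  We now apply Section~\ref{sec:wronskian} with $m=1$, $N=g$, $\Gamma'=\Gamma$ and
  $\sV=h_*\omega_{S/\Gamma}$. If $s$ is a local holomorphic section of $\sV$, then
  $s\wedge dt$ is a holomorphic $2$-form on $S$. So $I(s(t))$ is locally integrable.
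  By Lemma~\ref{lem:estimate} the meromorphic section $j(s)$ is locally square
  integrable, hence it has no pole. Lemma~\ref{lem:degree} gives
  $\deg h_*\omega_{S/\Gamma}\leq\frac12g(g+1)K_\sF\cdot\Gamma$.
\end{proof}

The next lemma is the case of curves of the orbifold form of Viehweg's hyperbolicity
conjecture, cf.~\cite{Taj16}, \cite{CP19}. It has a short direct proof.

\begin{lemma}\label{lem:hyperbolic}
  The divisor $K_B+\Delta$ is big.
\end{lemma}

\begin{proof}
  Let $\tau:B'\to B$ and $\sE$ be as in Proposition~\ref{prop:E}, with $m=2$. We may
  assume that the family extends to a stable curve over $B'$. Its total space has
  canonical singularities, so $\sE$ is the direct image of the square of its
  relative dualizing sheaf. In other words, $\sE$ is the pull-back of the cotangent
  bundle of the stack $\overline{\mathcal M}_g$ with logarithmic poles along the
  boundary. Since the variation is maximal, the codifferential of the moduli map
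  gives a non-zero rational map $\kappa:\bigwedge^q\sE\dashrightarrow\tau^*\omega_B$.
  It is regular over $B^\circ$.

  Let $P'\subset B'$ be a prime divisor that dominates a component $P$ of
  $B\setminus B^\circ$, with ramification index $e'$, and let $y$ be a local equation
  of $P$. The image of $\kappa$ consists of logarithmic forms, so $\kappa$ has a pole
  of order at most $e'$ along $P'$.

  Suppose that $\nu=\nu_P$ is finite. Near a general point of $P$, after the base
  change $y=w^\nu$, the moduli map lifts to Teichm\"uller space. This is a bounded
  pseudoconvex domain, so the lift extends across $w=0$ as a map to its closure.
  Teichm\"uller space is also complete hyperbolic, so the extension takes values in
  the domain itself. Thus the image of $\kappa$ consists of forms that are regular
  in the coordinate $w$. As $dw=\frac1\nu y^{1/\nu-1}dy$, the pole of $\kappa$ along
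  $P'$ has order at most $e'(1-1/\nu)$.

  Therefore $\kappa$ takes values in a line bundle $\sO_{B'}(\tau^*K_B+G)$ with
  $\tau_*G\leq(\deg\tau)\Delta$. This line bundle is big by
  Proposition~\ref{prop:E}\ref{E:big}. Pushing forward to $B$ proves the lemma.
\end{proof}

We can now finish the proof. Let $E$ be a prime divisor that maps onto $P$. The map
\eqref{eq:conormal} vanishes along $E$ to order at least $e_E-1$. The coefficient of
$E$ in $f^*\Delta$ is $e_E-e_E/\nu_P$. This is always at most $e_E$, and it is at most
$e_E-1$ if $E$ is not bad. Together with Lemma~\ref{lem:bad}, this gives
\[
  \deg f^*(K_B+\Delta)\leq\deg(K_X-K_\sF+D)\leq6g(g+1)\deg\sF\leq9g^2\deg\sF.
\]
By Lemma~\ref{lem:hyperbolic} and Fact~\ref{fact:HMX}, the linear system
$|\lfloor k_q(K_B+\Delta)\rfloor|$ yields a complete system of first integrals. Its
degree is at most $9k_q\,g^2\deg\sF$. The theorem follows from Lemma~\ref{lem:leaf},
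with $c_n=9k_{n-1}$.\qed

\begin{thebibliography}{BCHM10}

\bibitem[AK00]{AK00} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in
characteristic 0}, Invent. Math. \textbf{139} (2000), 241--273.

\bibitem[Ara71]{Ara71} S.~Ju.~Arakelov, \emph{Families of algebraic curves with fixed
degeneracies}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{35} (1971), 1269--1293.

\bibitem[BP08]{BP08} B.~Berndtsson and M.~P\u aun, \emph{Bergman kernels and the
pseudoeffectivity of relative canonical bundles}, Duke Math. J. \textbf{145} (2008),
341--378.

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon, and J.~McKernan,
\emph{Existence of minimal models for varieties of log general type}, J. Amer. Math.
Soc. \textbf{23} (2010), 405--468.

\bibitem[BM16]{BM16} F.~Bogomolov and M.~McQuillan, \emph{Rational curves on foliated
varieties}, Foliation theory in algebraic geometry, Springer, 2016, pp.~21--51.

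\bibitem[BM00]{BM00} M.~Brunella and L.~G.~Mendes, \emph{Bounding the degree of
solutions to Pfaff equations}, Publ. Mat. \textbf{44} (2000), 593--604.

\bibitem[CP19]{CP19} F.~Campana and M.~P\u aun, \emph{Foliations with positive slopes
and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES
\textbf{129} (2019), 1--49.

\bibitem[Car94]{Car94} M.~M.~Carnicer, \emph{The Poincar\'e problem in the
nondicritical case}, Ann. of Math. \textbf{140} (1994), 289--294.

\bibitem[CS26]{CS26} P.~Cascini and C.~Spicer, \emph{Recent progress on the Minimal
Model Program for foliations}, preprint, 2026, arXiv:2604.09027.

\bibitem[CLN91]{CLN91} D.~Cerveau and A.~Lins Neto, \emph{Holomorphic foliations in
$\mathbf{CP}(2)$ having an invariant algebraic curve}, Ann. Inst. Fourier \textbf{41}
(1991), 883--903.

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle, and R.~Lazarsfeld, \emph{Local positivity
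of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.

\bibitem[EK03]{EK03} E.~Esteves and S.~L.~Kleiman, \emph{Bounding solutions of Pfaff
equations}, Comm. Algebra \textbf{31} (2003), 3771--3793.

\bibitem[Fuj16]{Fuj16} O.~Fujino, \emph{Direct images of relative pluricanonical
bundles}, Algebr. Geom. \textbf{3} (2016), 50--62; Corrigendum, ibid., 261--263.

\bibitem[FM00]{FM00} O.~Fujino and S.~Mori, \emph{A canonical bundle formula},
J. Differential Geom. \textbf{56} (2000), 167--188.

\bibitem[HM06]{HM06} C.~D.~Hacon and J.~McKernan, \emph{Boundedness of pluricanonical
maps of varieties of general type}, Invent. Math. \textbf{166} (2006), 1--25.

\bibitem[HMX14]{HMX14} C.~D.~Hacon, J.~McKernan, and C.~Xu, \emph{ACC for log
canonical thresholds}, Ann. of Math. \textbf{180} (2014), 523--571.

\bibitem[HX13]{HX13} C.~D.~Hacon and C.~Xu, \emph{Existence of log canonical
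closures}, Invent. Math. \textbf{192} (2013), 161--195.

\bibitem[HJLL24]{HJLL} J.~Han, J.~Jiao, M.~Li, and J.~Liu, \emph{Volume of
algebraically integrable foliations and locally stable families}, preprint, 2024.

\bibitem[Kaw85]{Kaw85} Y.~Kawamata, \emph{Minimal models and the Kodaira dimension of
algebraic fiber spaces}, J. Reine Angew. Math. \textbf{363} (1985), 1--46.

\bibitem[Kol95]{Kol95} J.~Koll\'ar, \emph{Shafarevich maps and automorphic forms},
Princeton University Press, 1995.

\bibitem[Kol23]{Kol23} J.~Koll\'ar, \emph{Families of varieties of general type},
Cambridge Tracts in Mathematics, vol.~231, Cambridge University Press, 2023.

\bibitem[KT24]{KT24} S.~J.~Kov\'acs and B.~Taji, \emph{Arakelov inequalities in
higher dimensions}, J. Reine Angew. Math. \textbf{806} (2024), 115--145.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I},
Springer, 2004.

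\bibitem[LN02]{LN02} A.~Lins Neto, \emph{Some examples for the Poincar\'e and
Painlev\'e problems}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002), 231--266.

\bibitem[Pai97]{Pai97} P.~Painlev\'e, \emph{Le\c cons sur la th\'eorie analytique des
\'equations diff\'erentielles}, Hermann, Paris, 1897.

\bibitem[PT18]{PT18} M.~P\u aun and S.~Takayama, \emph{Positivity of twisted relative
pluricanonical bundles and their direct images}, J. Algebraic Geom. \textbf{27}
(2018), 211--272.

\bibitem[Per02]{Per02} J.~V.~Pereira, \emph{On the Poincar\'e problem for foliations
of general type}, Math. Ann. \textbf{323} (2002), 217--226.

\bibitem[PS19]{PS19} J.~V.~Pereira and R.~Svaldi, \emph{Effective algebraic
integration in bounded genus}, Algebr. Geom. \textbf{6} (2019), 454--485.

\bibitem[Poi91]{Poi91} H.~Poincar\'e, \emph{Sur l'int\'egration alg\'ebrique des
\'equations diff\'erentielles du premier ordre et du premier degr\'e}, Rend. Circ.
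Mat. Palermo \textbf{5} (1891), 161--191.

\bibitem[Sch73]{Sch73} W.~Schmid, \emph{Variation of Hodge structure: the
singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

\bibitem[Soa97]{Soa97} M.~G.~Soares, \emph{The Poincar\'e problem for hypersurfaces
invariant by one-dimensional foliations}, Invent. Math. \textbf{128} (1997),
495--500.

\bibitem[SS23]{SS23} C.~Spicer and R.~Svaldi, \emph{Effective generation for foliated
surfaces: results and applications}, J. Reine Angew. Math. \textbf{795} (2023),
45--84.

\bibitem[Taj16]{Taj16} B.~Taji, \emph{The isotriviality of smooth families of
canonically polarized manifolds over a special quasi-projective base}, Compos. Math.
\textbf{152} (2016), 1421--1434.

\bibitem[Tak06]{Tak06} S.~Takayama, \emph{Pluricanonical systems on algebraic
varieties of general type}, Invent. Math. \textbf{165} (2006), 551--587.

\bibitem[Vie83]{Vie83} E.~Viehweg, \emph{Weak positivity and the additivity of the
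Kodaira dimension II: the local Torelli map}, Classification of algebraic and
analytic manifolds (Katata, 1982), Progr. Math., vol.~39, Birkh\"auser, 1983,
pp.~567--589.

\end{thebibliography}

\appendix
\section{A correction to the proof of Lemma~\ref{lem:hyperbolic}}

In the case where $\nu=\nu_P$ is finite, complete hyperbolicity of Teichm\"uller
space does not by itself keep the extended lift inside the domain, as the punctured
disc shows. That step should be replaced by the following argument.

After the base change $y=w^\nu$ the monodromy is trivial. Suppose that the stable
fiber over the general point of $P'$ were singular. Then a power of the monodromy
would be a non-empty product of positive Dehn twists about disjoint essential curves,
and such a product has infinite order. So this fiber is smooth. Consequently the lift
to Teichm\"uller space extends across $w=0$, with values in the domain, after a
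further ramified base change. By Riemann's extension theorem it then extends in the
coordinate $w$ as well. This is all that the rest of the proof uses.

\end{document}
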